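\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fr}{\mathfrak r}
\newcommand{\vn}{\mathbf n}
\newcommand{\vt}{\mathbf t}
\newcommand{\ve}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\mathrm{p.v.}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3-D Immersed Boundary Problem with Bending and Stretching]{Global Regularity for the 3-D Stokes Immersed Boundary Problem with Bending and Stretching Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

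\begin{abstract}
We consider a closed membrane that resists bending and local changes of area, immersed in a three-dimensional Stokes flow. Its stretching obeys a critical nonlocal transport-diffusion equation on the moving surface. We prove that stretching alone never produces a singularity. For data of any size and genus, a smooth solution can break down at a finite time $T$ only if $\int_0^T\fr^{-3}dt=\infty$, where $\fr$ is the reach of the surface. We then take a membrane of spherical type whose free energy exceeds the least stretching energy allowed by its volume by less than $8\pi$. We show that it stays smooth and embedded for all time and converges to an evenly stretched equilibrium. No closeness to an equilibrium and no pointwise bound on the initial stretching is assumed.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the Problem}
A lipid bilayer stores energy when it bends and when its area per molecule departs from the preferred value. Li \cite{Li} starts from a free energy for surfaces in $\R^3$ that contains both effects. He passes to the analogous model for a closed string in the plane, and proves local well-posedness and the stability of circles. Here we treat the surface problem itself, for large data.

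Let $\Gamma_{op}$ be a smooth closed connected surface with area measure $\mu_{op}$ of total mass $m$. The membrane is a family of embeddings $X(\cdot,t):\Gamma_{op}\to\R^3$. Its image $\Gamma_t$ encloses a domain $\Omega_t$. It has area measure $\mu$, outward normal $\nu$, second fundamental form $A$ and mean curvature $H=\dv_\Gamma\nu$. The local stretching is $J=d\mu/d\mu_{op}$, and the free energy is
\begin{equation}\label{eq:E}
E=W(\Gamma)+\int_{\Gamma_{op}}e(J)\,d\mu_{op},\qquad W(\Gamma)=\frac14\int_\Gamma H^2d\mu .
\end{equation}
The surface energy of \cite{Li}, with zero spontaneous curvature and normalized bending modulus, corresponds to
\begin{equation}\label{eq:law}
e(J)=\frac{\mathfrak c_3}{2}(J-1)^2+\lambda J,\qquad \mathfrak c_3>0,\quad\lambda\ge0.
\end{equation}
The Gaussian curvature term is constant and is omitted. We allow every real analytic $e:(0,\infty)\to[0,\infty)$ with
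\begin{equation}\label{eq:hyp}
e''>0,\qquad J+J|e'(J)|\le C(1+e(J)).
\end{equation}

The tension is $\sigma=e'(J)$, and the elastic force per unit area is
\begin{equation}\label{eq:force}
f=\nabla_\Gamma\sigma-(\sigma H+\cW)\nu,\qquad \cW=-\frac12\Big(\Delta_\Gamma H+|A|^2H-\frac12H^3\Big).
\end{equation}
The immersed boundary problem is
\begin{equation}\label{eq:IB}
\left\{\begin{array}{ll}
-\Delta u+\nabla p=f\,\delta_{\Gamma_t},\quad \dv u=0&\text{in }\R^3,\\
u\to0,\quad p\to0&\text{as }|x|\to\infty,\\
\partial_tX=u(X,t),\quad X(\cdot,0)=X_0.&
\end{array}\right.
\end{equation}
By a solution we mean a smooth family of embeddings satisfying \eqref{eq:IB}.

\subsection{Related Results}
The formulation \eqref{eq:IB} is due to Peskin \cite{Pe}. For a planar string with stretching energy only, local well-posedness and the stability of circles were proved by Lin--Tong \cite{LT} and Mori--Rodenberg--Spirn \cite{MRS}. Tong \cite{To} constructed global solutions for a string that stays straight, and Tong--Wei \cite{TW} treated closed strings under a condition on their shape. Bending was added in \cite{Li}, and for inextensible strings in \cite{GKM}.

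In three dimensions, the problem without bending is locally well posed \cite{GKMS,CHN}, and the sphere is asymptotically stable \cite{GHKMZ}. For inextensible membranes with bending and surface viscosity, K\"ohne--Lengeler \cite{KL} proved local well-posedness and Lengeler \cite{Le} proved the stability of local minimizers. Kawakami, Zhou, Kuo, Mori and Young \cite{KZKMY} study a compressible membrane with density-dependent tension in Stokes flow, and analyze the stability of spheres and the equilibria that bifurcate from them. All these three-dimensional results are local in time or concern a neighborhood of an equilibrium.

Large-data results are known when the fluid is replaced by an $L^2$ gradient flow and stretching is ignored. Kuwert--Sch\"atzle \cite{KS} proved that the Willmore flow of spheres with $W\le8\pi$ converges. Rupp \cite{Ru} treated the flow with prescribed isoperimetric ratio under an additional energy bound. We know of no earlier global regularity theorem for large data for a membrane that both bends and stretches in a three-dimensional fluid.

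\subsection{Main Results}
The \emph{reach} of a closed embedded surface is
\[
\fr(\Gamma)=\inf_{x\neq y\in\Gamma}\frac{|x-y|^2}{2|(x-y)\cdot\nu(x)|}.
\]
It is the radius of the largest ball that can roll along both sides of $\Gamma$. It is small only if the curvature is large or two sheets are close. We assume \eqref{eq:hyp} throughout.

\begin{theorem}[Local existence and uniqueness]\label{thm:loc}
For every smooth embedding $X_0$, problem \eqref{eq:IB} has a unique maximal solution, defined on an interval $[0,T)$ with $0<T\le\infty$.
\end{theorem}

\begin{theorem}[Every singularity is geometric]\label{thm:crit}
Let $X_0$ have any genus and any energy. If $T<\infty$, then
\[
\int_0^T\fr(\Gamma_t)^{-3}\,dt=\infty .
\]
\end{theorem}

In particular, the stretching cannot blow up, degenerate or lose smoothness while the curvature stays bounded and the sheets stay apart.

Let $J_*=(36\pi|\Omega_0|^2)^{1/3}/m$. This is the stretching of an evenly stretched round sphere with the same volume as $\Omega_0$.

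\begin{theorem}[Global existence for large data]\label{thm:glob}
Suppose that $\Gamma_0$ is diffeomorphic to a sphere and
\begin{equation}\label{eq:thr}
E(X_0)<8\pi+m\min_{J\ge J_*}e(J).
\end{equation}
Then $T=\infty$, and $C^{-1}\le J\le C$ and $\fr(\Gamma_t)\ge C^{-1}$ for all $t\ge0$.
\end{theorem}

\begin{theorem}[Convergence to equilibrium]\label{thm:conv}
Under the assumptions of Theorem \ref{thm:glob}, $X(\cdot,t)$ converges in $C^\infty(\Gamma_{op})$ to an embedding $X_\infty$ as $t\to\infty$. The limit has constant stretching $J_\infty$, and $\cW+e'(J_\infty)H$ is constant on it.
\end{theorem}

Condition \eqref{eq:thr} admits shapes of every isoperimetric ratio, and arbitrarily large values of $\max J$ and $1/\min J$. See Section 7.

As in \cite{Li}, we describe the shape geometrically and follow the stretching along material points. To leading order,
\[
\partial_t\eta+\tfrac18\Lambda^3\eta=0,\qquad \partial_t\sigma+u\cdot\nabla\sigma+\tfrac14a(\sigma)\Lambda\sigma=0,\qquad u=\tfrac14\nabla\Lambda^{-1}\sigma,
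\]
where $\eta$ is a local graph function, $\Lambda=(-\Delta)^{1/2}$ on $\R^2$, and $a>0$. The energy is critical for the shape and supercritical for the tension, so the coupled system does not close in an energy estimate. We decouple it in three steps.

First, the tension acts on the shape only through a commutator. The energy dissipation $D$ controls this term without any bound on $J$. Hence a shape that is regular at scale $\ell$ stays so for a time of order $\ell^3$, in the manner of Leray's lifespan bound \cite{Ler}.

Second, on such a surface we prove a maximum principle for $J$ and a H\"older estimate for $\sigma$. The flat equation is a nonlocal porous medium equation of the critical order studied by Caffarelli--V\'azquez \cite{CV}. Our two-point argument builds on ideas of Kiselev--Nazarov--Volberg \cite{KNV}, Silvestre \cite{Si} and Constantin--Tarfulea--Vicol \cite{CTV}. It is arranged so that it needs no translation invariance, no incompressibility of the drift, and only square integrability in time of the forcing.

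Third, below $8\pi$ we prove $\fr^{-3}\le C(1+D)$ at each fixed time. This step uses the inversion argument of \cite{KS}.

Section 2 reformulates the problem, and Section 3 contains the a priori estimates. Theorems \ref{thm:loc} and \ref{thm:crit} are proved in Section 4, Theorem \ref{thm:glob} in Section 5, and Theorem \ref{thm:conv} in Section 6. Section 7 discusses the scope of the results. The appendices contain the linear theory and the monotonicity inequality.

\section{Reformulation of the Problem}
\subsection{The shape and the tension}
Along material points,
\begin{equation}\label{eq:J}
\frac{d}{dt}\log J=\dv_\Gamma u,\qquad \frac{d}{dt}\sigma=a(\sigma)\dv_\Gamma u,\qquad a(e'(J))=Je''(J)>0.
\end{equation}
The function $a$ is smooth on the open interval $e'((0,\infty))$. Since $f$ depends only on $(\Gamma,\sigma)$, this pair obeys a closed system: $\Gamma_t$ moves with normal velocity $u\cdot\nu$, and $\sigma$ satisfies \eqref{eq:J}.

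Conversely, a smooth solution of this system determines $X$ through $\partial_tX=u(X,t)$. Then $\sigma=e'(J)$ persists, because both sides solve the same ordinary differential equation.

For a vector field $v$ on $\R^3$, let $\delta W[v]=\int_\Gamma\cW\,v\cdot\nu\,d\mu$ be the first variation of $W$. Differentiating $H$ and $\mu$ along $x+\eps v(x)$, without integrating by parts, gives the second relation in
\begin{equation}\label{eq:weak}
\int_\Gamma f\cdot v=-\int_\Gamma\sigma\dv_\Gamma v-\delta W[v],\qquad |\delta W[v]|\le C\int_\Gamma\big(|A||\nabla^2v|+|A|^2|\nabla v|\big).
\end{equation}

\subsection{Velocity of the membrane}
The velocity is the single layer potential
\[
u=\cS f,\qquad \cS f(x)=\int_\Gamma G(x-y)f(y)\,d\mu(y),\qquad G(r)=\frac1{8\pi}\Big(\frac{Id}{|r|}+\frac{r\otimes r}{|r|^3}\Big).
\]
For a function $\tau$ on $\Gamma$ put $U\tau=\cS(\nabla_\Gamma\tau-\tau H\nu)$. Thus
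\[
u=U\sigma-\cS(\cW\nu),\qquad U1=-\cS(H\nu).
\]
With $r=x-y$, define
\[
k(x,y)=-\frac{r}{8\pi|r|^3}\Big(1-3\frac{(r\cdot\nu(y))^2}{|r|^2}\Big),\qquad \cL\tau(x)=\frac1{8\pi}\,\pv\!\int_\Gamma\frac{\tau(x)-\tau(y)}{|r|^3}\,d\mu(y).
\]

\begin{lemma}\label{lem:ker}
Let $\Gamma$ be smooth and closed, or the graph of a function in $C_c^\infty(\R^2)$. Let $\tau,\varphi\in C_c^\infty(\Gamma)$ and $x\in\Gamma$. Then $U\tau(x)=\pv\int_\Gamma k(x,y)\tau(y)\,d\mu(y)$, and
\begin{align}
|\dv_\Gamma\cS(\varphi\nu)(x)|&\le C\int_\Gamma\frac{|r\cdot\nu(y)|}{|r|^3}|\varphi(y)|,\label{eq:k1}\\
|\nu\cdot\nabla_\Gamma U\tau(x)|&\le C\int_\Gamma\frac{|r\cdot\nu(x)|}{|r|^4}|\tau(y)-\tau(x)|+|\tau\,\nabla_\Gamma U1|(x),\label{eq:k2}\\
|\dv_\Gamma U\tau+\cL\tau|(x)&\le C\int_\Gamma\frac{(r\cdot\nu(x))^2+(r\cdot\nu(y))^2}{|r|^5}|\tau(y)-\tau(x)|\notag\\
&\qquad+|\tau\dv_\Gamma U1|(x).\label{eq:k3}
\end{align}
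In \eqref{eq:k2}, $\nu$ is contracted with the components of $U\tau$.
\end{lemma}

\begin{proof}
For a symmetric matrix $B$, differentiation gives
\begin{equation}\label{eq:dG}
B_{jl}\,\partial_lG_{ij}(r)=\frac{r_i}{8\pi|r|^3}\Big(\operatorname{tr}B-3\frac{r\cdot Br}{|r|^2}\Big).
\end{equation}
Integrate by parts on $\Gamma\setminus B_\eps(x)$, and take for $B$ the tangential projection at $y$. The boundary integrand is odd to leading order, so its integral tends to zero. This gives the formula for $U\tau$.

The tangential derivative of a single layer is the principal value of the differentiated integral. Taking for $B$ the projection at $x$ therefore gives \eqref{eq:k1}. Applying the same fact to $\tau-\tau(x)$ and integrating by parts, again with an odd boundary term, we get
\[
\nabla_\Gamma U\tau(x)=\pv\!\int_\Gamma\nabla_{\Gamma,x}k(x,y)\big(\tau(y)-\tau(x)\big)d\mu(y)+\tau(x)\nabla_\Gamma U1(x).
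\]
Write $k=r\phi$, where the scalar $\phi$ is homogeneous of degree $-3$ in $r$. Then $\nu(x)\cdot\nabla_{\Gamma,x}k=(r\cdot\nu(x))\nabla_{\Gamma,x}\phi$, which gives \eqref{eq:k2}. Since $\dv_xk=0$,
\[
\dv_{\Gamma,x}k=-\phi-(r\cdot\nu(x))\,\partial_{\nu(x)}\phi,\qquad |\partial_{\nu(x)}\phi|\le C\frac{|r\cdot\nu(x)|+|r\cdot\nu(y)|}{|r|^5}.
\]
This gives \eqref{eq:k3}.
\end{proof}

\subsection{Contour Dynamic System}
Let $\Sigma$ be a smooth closed surface with outward normal $N$. For $\|h\|_\infty<\fr(\Sigma)$ let $X_h=\mathrm{id}+hN$ and $\Gamma_h=X_h(\Sigma)$. We pull back all quantities to $\Sigma$, and write $g_{ij}$ for the induced metric and $\gamma=(N\cdot\nu)^{-1}$. Then
\[
\cW=\mathcal P(h)h+\mathcal Q(h),\qquad \mathcal P(h)=\frac1{2\gamma}g^{ij}g^{kl}\nabla^4_{ijkl}.
\]
Here $\mathcal Q$ is a polynomial in $\nabla^2h,\nabla^3h$ with coefficients smooth in $(x,h,\nabla h)$, and
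\begin{equation}\label{eq:Q}
|\mathcal Q(h)|\le C(1+|\nabla^2h|)|\nabla^3h|+C(1+|\nabla^2h|)^3.
\end{equation}
Define a vector field $b$ on $\Sigma$ by $dX_h(b)=u-\gamma(u\cdot\nu)N$. The equations $h_t=\gamma\,u\cdot\nu$ and $\sigma_t+b\cdot\nabla\sigma=a\dv_\Gamma u$ become
\begin{align}
h_t+\cA_1h&=F_1:=\gamma\nu\cdot\big(U\sigma-\cS(\mathcal Q\nu)\big),\label{eq:h}\\
\sigma_t+\cA_2\sigma&=F_2:=-a\dv_\Gamma\cS\big((\cW+\sigma H)\nu\big),\label{eq:s}
\end{align}
where
\[
\cA_1(h)\phi=\gamma\nu\cdot\cS\big(\nu\,\mathcal P(h)\phi\big),\qquad \cA_2(h,a,b)\tau=b\cdot\nabla\tau-a\dv_\Gamma\cS(\nabla_\Gamma\tau).
\]

\subsection{Energy Dissipation}
Testing the Stokes equations with $u$ gives
\begin{equation}\label{eq:diss}
\frac{dE}{dt}=-D,\qquad D=\int_{\R^3}|\nabla u|^2dx,\qquad |\Omega_t|=|\Omega_0|.
\end{equation}
We have $\int_\Gamma|\sigma|d\mu=\int J|e'(J)|d\mu_{op}$. Hence \eqref{eq:hyp}, the Gauss--Bonnet theorem and the isoperimetric inequality give constants, depending only on the data, such that
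\begin{equation}\label{eq:K}
\int_{\Gamma_t}\big(|A|^2+|\sigma|\big)d\mu\le K,\qquad mJ_*\le|\Gamma_t|\le C.
\end{equation}
By Appendix B, $|\Gamma_t\cap B_\rho(x)|\le CK\rho^2$ for every ball.

To pass \emph{to scale $\ell$} means to replace
\[
(\Gamma,\ t,\ \sigma,\ u)\quad\text{by}\quad(\ell^{-1}\Gamma,\ \ell^{-3}t,\ \ell^2\sigma,\ \ell^2u).
\]
This preserves \eqref{eq:force}, the relation $u=\cS f$, and the law of motion of $\Gamma_t$. It also preserves $K$ and $\int D\,dt$, and it replaces $D$ by $\ell^3D$.

\section{A Priori Estimates}
\subsection{Preliminaries}
We use the theorem of Coifman, David and Meyer \cite{CDM}. If $\Phi$ is smooth and odd and $Y:\R^2\to\R^n$ is Lipschitz, then the kernel
\[
|x-y|^{-2}\,\Phi\Big(\frac{Y(x)-Y(y)}{|x-y|}\Big)
\]
defines a bounded operator on $L^p(\R^2)$ for $1<p<\infty$. Its norm is controlled by $p$, $\Phi$ and $\|\nabla Y\|_\infty$. Derivatives of the kernel with respect to $Y$ have the same form. Applying this to $\nabla G$ gives the following lemma.

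\begin{lemma}\label{lem:CDM}
In a bi-Lipschitz chart $Y$, the operators $\nabla\cS$ and $U$ are bounded on $L^p$, $1<p<\infty$, and depend smoothly on $\nabla Y\in L^\infty$.
\end{lemma}

Let $\DD_\rho\subset\R^2$ be the disc of radius $\rho$, and let $Z_\rho=\DD_\rho\times(-\rho,\rho)$. Fix a small absolute constant $\eps_0$. An orthonormal frame is \emph{flat} for $\Gamma$ if $\Gamma\cap Z_8$ is the graph of a function $\eta$ on $\DD_8$ with $\|\eta\|_{W^{2,12}}\le\eps_0$, and $\Omega$ lies below the graph. We write $\vn=(-\nabla\eta,1)$.

There is an absolute $R_0$ such that, if $\fr(\Gamma)\ge R_0$, then at every point of $\Gamma$ the \emph{tangent frame}, with $\ve_3=\nu$, is flat.

The next two lemmas concern a smooth pair $(\Gamma,\sigma)$ at a fixed time, with $u=\cS f$. The norm of $H^{-1/2}(\DD)$ is dual to the $H^{1/2}(\R^2)$ norm on $C_c^\infty(\DD)$.

\begin{lemma}\label{lem:dual}
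In a flat frame there are constants $s$ and $q$ such that
\[
\|\sigma-s\|_{H^{1/2}(\DD_7)}+\|\cW+\sigma H-q\|_{H^{-1/2}(\DD_7)}\le CD^{1/2}.
\]
In particular, $\|\sigma\|_{H^{1/2}(\DD_7)}\le C(K+D^{1/2})$.
\end{lemma}

\begin{proof}
Let $\beta\in C_c^\infty(\DD_7;\R^3)$ with $\int\beta_3=0$. Extend $\beta$ to $\R^3$, and correct the divergence in each half cylinder by the Bogovski\u\i\ operator. This gives a divergence-free $\hat v\in H^1_0(Z_{15/2})$ with trace $\beta$ on $y_3=0$ and $\|\hat v\|_{H^1}\le C\|\beta\|_{H^{1/2}}$. The field
\[
v(y',y_3+\eta(y'))=(\hat v',\ \hat v_3+\nabla\eta\cdot\hat v')(y)
\]
is also divergence-free. Since $\nabla^2\eta\in L^{12}$ and $\hat v\in L^6$, it satisfies $\|\nabla v\|_{L^2}\le C\|\beta\|_{H^{1/2}}$. Testing the Stokes equations with $v$ gives
\[
\Big|\int\partial_i\sigma\,\big(\beta_i+g^{ij}\partial_j\eta\,\beta_3\big)|\vn|\,dy'-\int(\cW+\sigma H)\beta_3\,dy'\Big|\le CD^{1/2}\|\beta\|_{H^{1/2}}.
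\]
Smooth functions of $\nabla\eta$ lie in $W^{1,12}$, so they are multipliers of $H^{1/2}$. Taking $\beta_3=0$ gives $\|\nabla\sigma\|_{H^{-1/2}(\DD_7)}\le CD^{1/2}$.

The Bogovski\u\i\ operator maps mean-zero $H^{-1/2}$ distributions supported in a closed disc boundedly to $H^{1/2}$ fields supported in that disc \cite{CM}. By duality we obtain the estimate for $\sigma-s$.

Taking $\beta_1=\beta_2=0$ now gives the second estimate, with
\begin{equation}\label{eq:q}
q=\int(\cW+\sigma H)\phi_0\,dy'
\end{equation}
for a fixed $\phi_0\in C_c^\infty(\DD_7)$ of integral one.
\end{proof}

\begin{lemma}\label{lem:ell}
If $\fr(\Gamma)\ge R_0$ and $D\le1$, then in every tangent frame
\[
|q|\le C\big(\|A\|_{L^2(\DD_8)}+\|\sigma\|_{L^1(\DD_8)}\big),\qquad \|\eta\|_{W^{3,4}(\DD_5)}\le C(K).
\]
\end{lemma}

\begin{proof}
Here $|A|\le1$. Since $\int\cW\phi_0\,dy'=\delta W[\phi_0\ve_3]$, the first bound follows from \eqref{eq:weak} and \eqref{eq:q}.

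By Lemma \ref{lem:dual} and \eqref{eq:force}, $\partial_i(|\vn|g^{ij}\partial_jH)$ is bounded in $H^{-1/2}(\DD_7)$. The coefficients are Lipschitz and $H$ is bounded. Interpolating the interior $H^1$ and $H^2$ estimates bounds $H$ in $H^{3/2}(\DD_6)\subset W^{1,4}(\DD_6)$. Now differentiate $\dv(\nabla\eta/|\vn|)=-H$ and apply the interior $W^{2,4}$ estimate to $\nabla\eta$.
\end{proof}

\subsection{Estimates of the shape}
\begin{definition}\label{def:ctrl}
A solution has \emph{controlled shape} on a time interval if there are $\ell,C>0$ with the following two properties.

\textup{(i)} At each time, every point of $\ell^{-1}\Gamma_t$ lies in the cylinder $Z_1$ of a flat frame in which $\|\eta\|_{B^{5/2}_{3,2}(\DD_2)}\le C$.

\textup{(ii)} $\int_{t_1}^{t_2}\|\cW\|_{L^3(\Gamma_t)}^2dt\le C(1+t_2-t_1)$ on every subinterval.
\end{definition}

The next proposition assumes nothing about $J$ beyond the energy bound.

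\begin{proposition}\label{pro:shape}
There is $\eps>0$, depending only on $K$, with the following property. Suppose that $0\le t_0<t_1\le T$ and
\[
\ell\le\eps\big(1+D(t_0)+\fr(\Gamma_{t_0})^{-3}\big)^{-1/3},\qquad t_1-t_0\le\eps\ell^3,\qquad \int_{t_0}^{t_1}D\,dt\le\eps.
\]
Then the shape is controlled on $[t_0,t_1)$ at scale $\ell$. The constant depends only on $\ell$ and the bounds \eqref{eq:K}.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Lemma \ref{lem:ell} applies to $\Gamma_{t_0}$ at scale $\ell_0=R_0^{-1}(1+D+\fr^{-3})^{-1/3}$, and $\ell\le R_0\eps\ell_0$. Pass to scale $\ell$ and set $t_0=0$. Then $\fr(\Gamma_0)\ge1/\eps$, and in every tangent frame of $\Gamma_0$ we have
\begin{equation}\label{eq:init}
\|\eta(0)\|_{W^{3,3}(\DD_8)}\le C\eps.
\end{equation}
The time interval now has length at most $\eps$. We keep these frames fixed.

Let $\eps_1\le\eps_0$ be a small constant, chosen below. Consider an interval $[0,t']$ on which $\Gamma_t$ is a normal graph over $\Gamma_0$ with $C^1$ norm at most $1/100$, and on which
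\begin{equation}\label{eq:boot}
\|\eta(t)\|_{W^{2,12}(\DD_8)}\le\eps_1\quad\text{in every frame.}
\end{equation}
By continuity it suffices to improve these two bounds.

\emph{Step 2: the localized equation.} Let $\chi_\rho\in C_c^\infty(\DD_{\rho+1})$ equal one on $\DD_\rho$. We claim that
\begin{equation}\label{eq:claim}
\big\|(\partial_t+\tfrac18\Lambda^3)(\chi_2\eta)\big\|_{W^{1,3}(\R^2)}\le C\eps_1\|\eta\|_{W^{4,3}(\DD_8)}+C(\eps_1)+CD^{1/2}.
\end{equation}
Choose $\zeta\in C_c^\infty(Z_6)$ equal to one on $Z_5$ and equal to $\chi_5(y')$ for $|y_3|\le1$. We have $\eta_t=\vn\cdot u$ and
\[
u=u^{far}-\cS(\zeta\cW\nu)+U(\zeta\sigma),\qquad u^{far}=\cS\big((1-\zeta)f-\sigma\nabla_\Gamma\zeta\big).
\]
The last two terms in $u$ may be computed on the entire graph of $\tilde\eta=\chi_7\eta$. We estimate the three terms on $\DD_4$.

\emph{The far field.} For $x\in Z_4$, apply \eqref{eq:weak} to the rows of $(1-\zeta)G(x-\cdot)$ and their $x$-derivatives. This gives
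\[
\|u^{far}\|_{C^1(Z_4)}\le C\int_\Gamma\Big(|\sigma|+|A|^2+\frac{|A|}{(1+|y|)^3}\Big)d\mu\le C,
\]
by \eqref{eq:K} and the quadratic area growth. So $\|\vn\cdot u^{far}\|_{W^{1,3}(\DD_4)}\le C$.

\emph{The bending term.} Pointwise,
\[
\big|\cW\vn-\tfrac12\Delta^2\eta\,\ve_3\big|\le C\big(|\nabla\eta||\nabla^4\eta|+|\nabla^2\eta||\nabla^3\eta|+|\nabla^2\eta|^3\big).
\]
By \eqref{eq:boot}, the right side has $L^3$ norm at most $C\eps_1\|\eta\|_{W^{4,3}}$. On a plane, $\ve_3\cdot G\ve_3$ is the kernel of $\frac14\Lambda^{-1}$. Lemma \ref{lem:CDM}, together with $\|\nabla\vn\|_{L^3}\le C\eps_1$ and $W^{1,3}\subset L^\infty$, therefore gives
\[
\big\|\vn\cdot\cS(\zeta\cW\nu)-\tfrac18\Lambda^{-1}(\chi_5\Delta^2\eta)\big\|_{W^{1,3}(\DD_4)}\le C\eps_1\|\eta\|_{W^{4,3}(\DD_8)}.
\]
Moreover,
\[
\chi_2\Lambda^{-1}(\chi_5\Delta^2\eta)-\Lambda^3(\chi_2\eta)=[\chi_2,\Lambda^3]\tilde\eta-\chi_2\Lambda^{-1}\big((1-\chi_5)\Delta^2\tilde\eta\big).
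\]
The commutator has order two, and the last term is smoothing. So this difference is bounded in $W^{1,3}(\R^2)$ by $C\|\eta\|_{W^{3,3}}\le C\eps_1\|\eta\|_{W^{4,3}}+C(\eps_1)$.

\emph{The tension term.} Put $\tau=\zeta\sigma$. Lemma \ref{lem:dual} gives $\|\tau\|_{H^{1/2}}\le C(1+D^{1/2})$. By Lemma \ref{lem:CDM} and $H^{1/2}\subset L^4$, the functions $U\tau$, $|\nabla\vn||U\tau|$ and $\tau\nabla U1$ are bounded in $L^3(\DD_4)$ by $C\|\tau\|_{H^{1/2}}$. By \eqref{eq:k2}, it remains to bound
\[
R(x)=\int_{\R^2}\frac{|\tau(x+z)-\tau(x)|\,|\tilde\eta(x+z)-\tilde\eta(x)-z\cdot\nabla\tilde\eta(x)|}{|z|^4}\,dz.
\]
For $0<s<1$ let
\[
S_s\phi(x)=\Big(\int_{\R^2}\frac{|\phi(x+z)-\phi(x)|^2}{|z|^{2+2s}}dz\Big)^{1/2}.
\]
Stein \cite{St} proved that $\|S_s\phi\|_{L^p}\le C\|\phi\|_{H^{s,p}}$ for $2\le p<\infty$, where $H^{s,p}$ is the Bessel potential space. Write the Taylor remainder as $\int_0^1z\cdot(\nabla\tilde\eta(x+\theta z)-\nabla\tilde\eta(x))d\theta$. The Cauchy--Schwarz inequality then gives $R\le S_{1/12}\tau\cdot S_{11/12}\nabla\tilde\eta$. By Sobolev embedding,
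\[
\|R\|_{L^3}\le C\|\tau\|_{H^{1/12,\,24/7}}\|\nabla\tilde\eta\|_{H^{11/12,\,24}}\le C\|\tau\|_{H^{1/2}}\|\tilde\eta\|_{W^{2,12}}.
\]
This proves \eqref{eq:claim}.

\emph{Step 3: closing the estimate.} With suprema over all frames and $t\le t'$, put
\begin{align*}
\mathcal N&=\sup\|\eta(t)\|_{W^{2,12}(\DD_8)}+\sup\|\eta\|_{L^2(0,t';W^{4,3}(\DD_8))},\\
\mathcal N'&=\sup\|\eta(t)\|_{B^{5/2}_{3,2}(\DD_2)}+\sup\|\eta\|_{L^2(0,t';W^{4,3}(\DD_2))}.
\end{align*}
Both are finite because the solution is smooth. Maximal $L^2$ regularity for $\partial_t+\frac18\Lambda^3$ in $W^{1,3}$, with \eqref{eq:init} and \eqref{eq:claim}, gives
\[
\mathcal N'\le C\eps_1\mathcal N+C(\eps_1)\eps^{1/2}.
\]

Next we show $\mathcal N\le C\mathcal N'$. We have $B^{5/2}_{3,2}\subset W^{2,12}$. So $\mathcal N'$ controls the geometric quantities $\|A\|_{L^\infty_tL^{12}}$ and $\|\nabla_\Gamma^2A\|_{L^2_tL^3}$ in every cylinder $Z_2$. A bounded number of these cylinders, independent of $t$, cover $\Gamma_t\cap Z_8$. In the given frame,
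\begin{gather*}
\|\eta\|_{W^{2,12}(\DD_8)}\le C\big(\|A\|_{L^{12}(\DD_8)}+\|\eta\|_{W^{2,12}(\DD_2)}\big),\\
\|\eta\|_{W^{4,3}(\DD_8)}\le C\big(\|\nabla_\Gamma^2A\|_{L^3(\DD_8)}+\|\eta\|_{W^{2,12}(\DD_8)}\big).
\end{gather*}
In the second inequality the nonlinear terms are absorbed by \eqref{eq:boot}. Hence $\mathcal N\le C\mathcal N'$.

Choose first $\eps_1$ and then $\eps$ small. We get $\mathcal N+\mathcal N'\le C(\eps_1)\eps^{1/2}\le\eps_1/2$. This improves \eqref{eq:boot} and the $C^1$ bound on the normal graph, so the estimates hold on the whole interval. They give (i). They also give (ii), since the number of frames needed to cover the surface is bounded in terms of $\ell$ and the area.
\end{proof}

\subsection{Estimates of the stretching}
In this subsection the shape is controlled on $[t_*,T)$, and constants are independent of $t$. The surfaces are connected and are covered by a bounded number of flat frames. Since $W^{2,12}\subset C^{1,5/6}$, for all $x,y\in\Gamma_t$ we have
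\begin{equation}\label{eq:geo}
|\nu(x)-\nu(y)|\le C|x-y|^{5/6},\quad |(x-y)\cdot\nu(y)|\le C|x-y|^{11/6},\quad \|H\|_{L^{12}}\le C.
\end{equation}
Let $\bar\sigma$ be the mean of $\sigma$ on $\Gamma_t$. Applying Lemma \ref{lem:dual} in overlapping frames, and using \eqref{eq:K}, gives
\begin{equation}\label{eq:osc}
\|\sigma-\bar\sigma\|_{L^4}\le CD^{1/2},\qquad |\bar\sigma|\le C.
\end{equation}
By \eqref{eq:geo}, the kernel in \eqref{eq:k1} is $O(|r|^{-7/6})$ and lies in $L^{3/2}$. The kernel in \eqref{eq:k3} is $O(|r|^{-4/3})$ and lies in $L^{4/3}$. Therefore
\begin{equation}\label{eq:div}
\dv_\Gamma u=-\cL\sigma+g_\sigma,\qquad |g_\sigma(x)|\le C\big(\Theta(t)+|\sigma(x)|\big),
\end{equation}
where
\begin{equation}\label{eq:Theta}
\Theta=1+D^{1/2}+\|\cW\|_{L^3},\qquad \int_{t_1}^{t_2}\Theta^2dt\le C(1+t_2-t_1).
\end{equation}

\begin{proposition}\label{pro:J}
On $[t_*,T)$ we have $C^{-1}\le J\le C$.
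\end{proposition}

\begin{proof}
Put $J_-=J_*/2$. The set $\{J<J_-\}$ has area at most $mJ_-\le|\Gamma_t|/2$. So \eqref{eq:osc} gives $\bar\sigma\ge e'(J_-)-CD^{1/2}$.

Let $x$ be a minimum point of $J$, and hence of $\sigma$, and suppose that $J(x)\le J_-/2$. With $c_1=e'(J_-)-e'(J_-/2)>0$,
\[
\bar\sigma-\sigma(x)\ge\max\{0,\ c_1-CD^{1/2}\}.
\]
The integrand of $-\cL\sigma(x)$ is nonnegative. Discarding $|x-y|<\rho$ for small $\rho$ gives
\[
-\cL\sigma(x)\ge\frac c\rho\big(\bar\sigma-\sigma(x)\big)-C\rho^{-3}D^{1/2}.
\]
By \eqref{eq:div} and $|\bar\sigma|\le C$,
\[
\dv_\Gamma u(x)\ge\Big(\frac c\rho-C\Big)\big(\bar\sigma-\sigma(x)\big)-C\Theta-C\rho^{-3}D^{1/2}.
\]
Given any $L>0$, we can thus choose $\rho$ so that, for almost every $t$ with $\min J\le J_-/2$,
\[
\frac{d}{dt}\log\min J\ge L-C\Theta^2-C_LD,
\]
with $C$ independent of $L$. Choose $L$ large in terms of \eqref{eq:Theta}, and recall that $\int D\,dt\le E(X_0)$. Then $\log\min J$ decreases by at most a fixed amount on any interval where $\min J\le J_-/2$. This proves the lower bound.

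Next put $J_+=2\sup_t|\Gamma_t|/m$. The set $\{J\le J_+\}$ has $\mu_{op}$-measure at least $m/2$. By the lower bound, its area is at least $c>0$. Hence $\bar\sigma\le e'(J_+)+CD^{1/2}$. The same argument, at a maximum point with $J\ge2J_+$, gives the upper bound.
\end{proof}

Thus $\sigma$ is bounded, and $0<a_1\le a(\sigma)\le a_2$. This controls the tension in a critical norm. We now obtain a subcritical bound.

\begin{proposition}\label{pro:hol}
There is $\alpha\in(0,1/2]$ such that $\|\sigma\|_{C^\alpha(\Gamma_t)}\le C$ on $[t_*,T)$.
\end{proposition}

\begin{proof}
Until $\alpha$ is fixed, constants do not depend on $\alpha\in(0,1/2]$. Let
\[
M(t)=\max_{x,y\in\Gamma_t}\frac{\sigma(x)-\sigma(y)}{|x-y|^\alpha}.
\]
This function is locally Lipschitz. At a maximizing pair $x,y$ write
\[
\xi=|x-y|,\qquad \vt=(x-y)/\xi,\qquad \omega=M\xi^\alpha=\sigma(x)-\sigma(y)\le C.
\]
We only consider $M\ge M_0(\alpha)\ge1$, with $M_0$ so large that $\xi\le1$ and $\xi$ is much smaller than $\ell$. Following the two material points, for almost every such $t$ we have
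\begin{equation}\label{eq:M}
\xi^\alpha M'=(a\dv_\Gamma u)(x)-(a\dv_\Gamma u)(y)-\frac{\alpha\omega}{\xi}\,\vt\cdot\big(u(x)-u(y)\big).
\end{equation}
Writing $\Gamma_t$ as a graph over its tangent plane and using oddness, \eqref{eq:geo} gives, for $\rho\le\xi$,
\begin{equation}\label{eq:canc}
\Big|\pv\!\int_{\Gamma\cap B_\rho(x)}\frac{x-z}{|x-z|^3}\,d\mu(z)\Big|+\Big|\pv\!\int_{\Gamma\cap B_\rho(x)}k(x,z)\,d\mu(z)\Big|\le C.
\end{equation}

\emph{Step 1: the dissipation.} Put $w_y(z)=M|z-y|^\alpha$ and $w_x(z)=M|z-x|^\alpha$, and define
\[
\phi=\sigma(y)+w_y-\sigma,\qquad \psi=\sigma-\sigma(x)+w_x.
\]
Both are nonnegative, and $\phi(x)=\psi(y)=0$. Let
\[
I_x=\frac1{8\pi}\int_\Gamma\frac{\phi(z)}{|x-z|^3}d\mu,\qquad I_y=\frac1{8\pi}\int_\Gamma\frac{\psi(z)}{|y-z|^3}d\mu,\qquad I=I_x+I_y.
\]
On the annulus $2\xi\le|z-x|\le3\xi$ we have $\phi+\psi=w_x+w_y-\omega\ge\omega$. Hence
\begin{equation}\label{eq:I}
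I\ge c\,\omega/\xi.
\end{equation}
Also $\cL\sigma(x)=\cL w_y(x)+I_x$ and $\cL\sigma(y)=-\cL w_x(y)-I_y$.

We claim that $|\cL w_y(x)|\le C\alpha\omega/\xi$. For $|z-x|\le\xi/2$, use Taylor's formula and \eqref{eq:canc}, noting that $|\nabla^jw_y|\le C\alpha\omega\xi^{-j}$ there for $j=1,2$. Elsewhere use
\[
|w_y(z)-w_y(x)|=\omega|s^\alpha-1|\le\alpha\omega(1+s^{1/2})|\log s|,\qquad s=|z-y|/\xi,
\]
and the quadratic area growth. The same bound holds for $\cL w_x(y)$. With \eqref{eq:div} and \eqref{eq:I} we obtain
\begin{equation}\label{eq:damp}
(a\dv_\Gamma u)(x)-(a\dv_\Gamma u)(y)\le-a_1I+C\alpha I+C\Theta.
\end{equation}

\emph{Step 2: the drift of a normal force.} We claim that
\begin{equation}\label{eq:nd}
\big|\vt\cdot\big(\cS(\varphi\nu)(x)-\cS(\varphi\nu)(y)\big)\big|\le C\xi\|\varphi\|_{L^3}.
\end{equation}
For $|z-x|\ge2\xi$, differentiate along the segment from $y$ to $x$, using \eqref{eq:dG} with $B=\vt\otimes\vt$. By \eqref{eq:geo},
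\[
\big|\vt\cdot\big(G(x-z)-G(y-z)\big)\nu(z)\big|\le C\xi|x-z|^{-7/6}.
\]
For $|z-x|<2\xi$ we have $|\vt\cdot\nu(z)|\le C\xi^{5/6}$. So there the same quantity is at most $C\xi^{5/6}(|x-z|^{-1}+|y-z|^{-1})$. The $L^{3/2}$ norms of the two bounds are at most $C\xi$ and $C\xi^{7/6}$. This proves \eqref{eq:nd}.

\emph{Step 3: the drift of the tension.} Put $\tau=\sigma-\sigma(y)$. Then
\[
u=U\tau-\cS\big((\cW+\sigma(y)H)\nu\big),\qquad \tau=w_y-\phi=\omega-w_x+\psi.
\]
In the formula for $U\tau(x)-U\tau(y)$, the region $|z-y|\ge2\xi$ contributes at most
\[
C\int_{|z-y|\ge2\xi}\frac{\xi}{|z-y|^3}\,M|z-y|^\alpha d\mu\le C\omega.
\]
On $|z-y|<2\xi$ we use the first expression for $\tau$ in $U\tau(x)$, and the second in $U\tau(y)$. There $|k(x,z)|\le C\xi|x-z|^{-3}$ and $|k(y,z)|\le C\xi|y-z|^{-3}$. So $\phi$ and $\psi$ contribute at most $C\xi I$. Since $|s^\alpha-1|\le|s-1|$, we have
\[
|w_y(z)-\omega|\le\omega|z-x|/\xi,\qquad |w_x(z)-\omega|\le\omega|z-y|/\xi.
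\]
Together with \eqref{eq:canc}, this shows that $w_y$ and $\omega-w_x$ contribute at most $C\omega$. By \eqref{eq:I} and \eqref{eq:nd},
\begin{equation}\label{eq:drift}
\big|\vt\cdot(u(x)-u(y))\big|\le C\xi(I+\Theta).
\end{equation}

\emph{Step 4: conclusion.} Insert \eqref{eq:damp} and \eqref{eq:drift} into \eqref{eq:M}, and use $\omega\le C$. This gives $\xi^\alpha M'\le(-a_1+C\alpha)I+C\Theta$. Fix $\alpha$ with $C\alpha\le a_1/2$. By \eqref{eq:I}, $\xi\le1$ and $M\ge1$,
\[
M'\le-\frac{cM}{\xi}+C\xi^{-1/2}\Theta\le-\frac c2M+C\Theta^2\qquad\text{whenever }M\ge M_0.
\]
By \eqref{eq:Theta}, $M$ is bounded.
\end{proof}

\section{Existence and Uniqueness of the Local-in-Time Solution}
\subsection{Solutions of the contour dynamic system}
For $w=(h,\sigma)$ on $\Sigma$ we use the spaces
\[
\XX_0=W^{1,6}\times L^6,\qquad \XX_1=W^{4,6}\times W^{1,6},\qquad \XX=B^{7/2}_{6,6}\times B^{5/6}_{6,6}.
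\]
The space $\XX\subset C^3\times C^{1/2}$ is the trace space of
\[
\mathbb E_\delta=L^6(0,\delta;\XX_1)\cap W^{1,6}(0,\delta;\XX_0).
\]
We call $w\in\XX$ \emph{admissible} if $\|h\|_\infty<\fr(\Sigma)$ and $\sigma$ takes values in $e'((0,\infty))$.

\begin{proposition}\label{pro:loc}
Every admissible $w_*$ has a neighborhood in $\XX$ and a time $\delta>0$ with the following property. For all data $w_0$ in this neighborhood, system \eqref{eq:h}--\eqref{eq:s} has a unique solution in $\mathbb E_\delta$. The solution is smooth for $t>0$, and up to $t=0$ if $w_0$ is smooth. For $0<t<\delta$ and every $j$, the $C^j$ norm of $w(t)$ is locally bounded as a function of $w_0$.
\end{proposition}

\begin{proof}
Write the single layer with respect to the area measure of $\Sigma$. It is then symmetric. By Lemma \ref{lem:CDM} it maps $L^p$ to $W^{1,p}$ and depends smoothly on $h\in C^1$. By duality and interpolation it also maps $B^{-1/2}_{6,6}$ to $B^{1/2}_{6,6}\subset C^0$. Hence $w\mapsto b$ is smooth from admissible $w\in\XX$ to $C^0$.

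Consider the two coupling terms $\gamma\nu\cdot U\sigma$ and $a\dv_\Gamma\cS(\nu\mathcal P(h)h)$. By \eqref{eq:k2} and Lemma \ref{lem:CDM}, for every $\alpha\in(0,1/2]$,
\begin{equation}\label{eq:coup}
\|\gamma\nu\cdot U\tau\|_{W^{1,6}}\le C_\alpha(1+\|h\|_{C^2})\|\tau\|_{C^\alpha},
\end{equation}
with a constant that is locally uniform for $h\in W^{2,6}$. So $\tau\mapsto\gamma\nu\cdot U\tau$ is compact on $W^{1,6}$. The kernel in \eqref{eq:k1} is weakly singular, so $\phi\mapsto a\dv_\Gamma\cS(\nu\mathcal P(h)\phi)$ is compact from $W^{4,6}$ to $L^6$.

Moving these two terms to the left, the system takes the form
\[
w_t+\cA(w)w=F(w).
\]
Here $(\cA,F)$ is smooth from admissible $w\in\XX$ to $\mathrm{Lin}(\XX_1,\XX_0)\times\XX_0$, and $\cA(w)$ is a compact perturbation of $\mathrm{diag}(\cA_1,\cA_2)$. By Lemma \ref{lem:MR}, $\cA(w)$ has maximal regularity. Existence and uniqueness, with a locally uniform time, follow from \cite[Theorem 5.1.1]{PS}.

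For smoothness we use the parameter trick of Angenent \cite{An}. Replace $u$ by $\theta u+\mathbf c$, with $(\theta,\mathbf c)\in\R\times\R^3$ near $(1,0)$. For small $\delta$, the implicit function theorem in $\mathbb E_\delta$ shows that the solution $w^{\theta,\mathbf c}$ depends smoothly on $(w_0,\theta,\mathbf c)$. The translated pair
\[
\big(\Gamma_{\theta t}+t\mathbf c,\ \sigma(\cdot-t\mathbf c,\theta t)\big)
\]
solves the same problem. It lies in the same class, because $h$ is bounded in $C^3$. By uniqueness it equals $w^{\theta,\mathbf c}$. Thus
\[
x-t\mathbf c+h^{\theta,\mathbf c}(x,t)N(x)\in\Gamma_{\theta t},
\]
and the tension at this point is $\sigma^{\theta,\mathbf c}(x,t)$. Fix $t>0$ and $x$, and let $\mathbf c$ vary in $T_x\Sigma$. This represents the surface and its tension by smooth functions of space and time, with bounds that are locally uniform in $w_0$.

If $w_0$ is smooth, its translates depend smoothly on the translation in $\XX$. The same argument then bounds all spatial derivatives up to $t=0$. The equations give the time derivatives.
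\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Apply Proposition \ref{pro:loc} with $\Sigma=\Gamma_0$, and recover $X$ as in Section 2.1. Local uniqueness gives a unique maximal solution.
\end{proof}

\subsection{Continuation of solutions}
\begin{proposition}\label{pro:cont}
Suppose that the maximal solution has controlled shape on $[t_*,T)$. Then $T=\infty$. Moreover $J$ and $\fr(\Gamma_t)$ stay between positive constants, and all derivatives of $A$ and $\sigma$ are bounded uniformly in time.
\end{proposition}

\begin{proof}
Let $t_n\to T$ and $x_n\in\Gamma_{t_n}$. We show that a subsequence of $(\Gamma_{t_n}-x_n,\sigma(t_n))$ converges in $\XX$, over a suitable $\Sigma$, to an admissible limit.

\emph{Step 1: a weak limit.} The embedding $B^{5/2}_{3,2}(\DD_2)\subset W^{2,6}(\DD_2)$ is compact. By Propositions \ref{pro:J} and \ref{pro:hol}, a subsequence converges in $W^{2,6}\times C^{\alpha/2}$ to an embedded surface with a tension. Mollifying this surface gives a smooth $\Sigma$ over which the limit is a pair $(h_*,\sigma_*)$.

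For $\varphi\in C^1_c(\R^3)$, the trace theorem and the lower bound on $J$ give
\[
\Big|\frac d{dt}\int_{\Gamma_{op}}\varphi(X)\,d\mu_{op}\Big|\le C\|\nabla\varphi\|_\infty D^{1/2}.
\]
The measure $J^{-1}\mu$ determines both the surface and the tension. So every sequence of times $s_n$ with $s_n-t_n\to0$ gives the same limit. Consequently, if $\delta$ is small and $n$ is large, $(h,\sigma)$ is as close as we wish to $(h_*,\sigma_*)$ in $W^{2,6}\times C^{\alpha/2}$ on $[t_n-\delta,t_n]$.

\emph{Step 2: the shape.} By \eqref{eq:Q}, \eqref{eq:coup} and the $W^{2,6}$ bound on $h$, for every $\eps'>0$,
\[
\|F_1\|_{W^{1,6}}\le C\big(1+\|h\|_{C^3}+\|h\|_{C^2}^2\big)\le\eps'\|h\|_{W^{4,6}}+C(\eps').
\]
Here we used $\|h\|_{C^2}\le C\|h\|_{W^{2,6}}^{5/6}\|h\|_{W^{4,6}}^{1/6}$ and the compactness of $W^{4,6}\subset C^3$. Also $\cA_1(h(t))$ is close to $\cA_1(h_*)$ in operator norm.

Multiply \eqref{eq:h} by a time cutoff that vanishes at $t_n-\delta$. Apply maximal $L^{12}$ regularity for $\cA_1(h_*)$, and absorb the small terms. On $[t_n-\delta/2,t_n]$ this bounds $h$, uniformly in $n$, in
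\[
L^{12}_tW^{4,6}\cap W^{1,12}_tW^{1,6}\subset C_tB^{15/4}_{6,12}.
\]

\emph{Step 3: the tension.} By interpolation, $h$ is close to $h_*$ in $B^{7/2}_{6,6}$ on a shorter interval. We have
\[
U\sigma(x)=\int_\Gamma k(x,y)\big(\sigma(y)-\sigma(x)\big)d\mu(y)+\sigma(x)U1(x).
\]
This formula and the mapping properties in the proof of Proposition \ref{pro:loc} show that $b\in C^0$ depends continuously on $(h,\sigma)\in B^{7/2}_{6,6}\times C^{\alpha/2}$. So $\cA_2$ is close to its value at $(h_*,\sigma_*)$. By Step 2, $F_2$ is bounded in $L^{12}_tL^6$.

Maximal regularity for \eqref{eq:s}, again with a time cutoff, bounds $\sigma(t_n)$ in $B^{11/12}_{6,12}$. The space $B^{15/4}_{6,12}\times B^{11/12}_{6,12}$ embeds compactly in $\XX$. This proves the claim.

\emph{Step 4: conclusion.} Proposition \ref{pro:loc} gives a lifespan from $t_n$ that is independent of $n$. So $T=\infty$. The trajectory is precompact modulo translations, so finitely many of the neighborhoods in Proposition \ref{pro:loc} cover it. The smoothing estimate of that proposition gives the uniform bounds on derivatives. With Definition \ref{def:ctrl}(i), they bound the reach from below.
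\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Suppose that $T<\infty$ and that $\fr^{-3}$ is integrable. Then $\Psi=1+D+\fr^{-3}$ is integrable on $(0,T)$, so $\liminf_{t\to T}(T-t)\Psi(t)=0$. Choose $t_0$ with
\[
(T-t_0)\Psi(t_0)\le\eps^4,\qquad \int_{t_0}^TD\,dt\le\eps.
\]
Proposition \ref{pro:shape} applies with $\ell=\eps\Psi(t_0)^{-1/3}$ and $t_1=T$. Proposition \ref{pro:cont} then gives $T=\infty$, a contradiction.
\end{proof}

\section{Existence of Global-in-Time Solutions below $8\pi$}
We first show that, below $8\pi$, sheets cannot approach each other unless the curvature is large.

\begin{lemma}\label{lem:reach}
If $W(\Gamma)\le8\pi-\delta$, then $\fr(\Gamma)\ge c(\delta)/\max|A|$.
\end{lemma}

\begin{proof}
Scale so that $\max|A|=1$. By \eqref{eq:mono},
\[
|\Gamma\cap B_\rho(x)|\le(2\pi-\delta/4+C\rho)\rho^2.
\]
An intrinsic disc of small radius $\rho$ is a graph over its tangent plane, with area at least $\pi\rho^2(1-C\rho^2)$. Suppose that $|x-y|\le\rho^2$ and that the intrinsic distance of $x$ and $y$ is at least $2\rho$. Then $B_{\rho+\rho^2}(x)$ contains two disjoint such discs. This is impossible if $\rho=\rho(\delta)$ is small.

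So pairs with $|x-y|\le\rho^2$ lie in one graph and satisfy $|(x-y)\cdot\nu(x)|\le C|x-y|^2$. For the other pairs this inequality holds with the constant $\rho^{-2}$.
\end{proof}

We use two results on Willmore surfaces, that is, surfaces with $\cW=0$.

Kuwert and Sch\"atzle \cite[Section 4]{KS} consider a smooth, properly embedded, noncompact Willmore surface $S\subset\R^3$ with
\[
\int_S|A|^2<\infty,\qquad \limsup_{\rho\to\infty}\frac{|S\cap B_\rho|}{\pi\rho^2}<2.
\]
They prove that its image under inversion at a point outside $S$, completed by the image of infinity, is a smooth closed embedded Willmore surface.

By Bryant's classification \cite{Br}, every embedded Willmore sphere is round.

\begin{proposition}\label{pro:static}
Let $\Gamma$ be a smooth embedded sphere with $W(\Gamma)\le8\pi-\delta$, and let $(\Gamma,\sigma)$ satisfy \eqref{eq:K}. Then
\[
\fr(\Gamma)^{-3}\le C(1+D),
\]
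where $C$ depends only on $\delta$ and the constants in \eqref{eq:K}.
\end{proposition}

\begin{proof}
Otherwise there are pairs $(\Gamma_n,\sigma_n)$ with $\fr(\Gamma_n)^{-3}\ge n(1+D_n)$. Pass to the scale at which $\fr(\Gamma_n)=R_0$. Then $D_n\to0$ and $|\Gamma_n|\to\infty$, while $K$ is unchanged. By Lemma \ref{lem:reach} we may translate so that $0\in\Gamma_n$ and $|A_n(0)|\ge c>0$.

By Lemma \ref{lem:ell}, a subsequence converges in $C^2_{loc}$, with multiplicity one, to a properly embedded surface $S'$. Let $S$ be its component through $0$. Then $|A(0)|\ge c$ and $\int_{S'}|A|^2\le K$. The surface $S$ is noncompact, since otherwise the connected surfaces $\Gamma_n$ would have bounded area. It has bounded curvature, so its area is infinite.

By Lemma \ref{lem:dual} and $D_n\to0$, along a subsequence $\sigma_n$ converges in $L^2_{loc}$ to a constant on $S$. This constant vanishes because $\int|\sigma_n|\le K$. The same lemma shows that $\cW$ equals a constant $q$ on $S$ in the sense of distributions. Here we use that $\delta W[v]$ is continuous under $C^2$ convergence.

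By Lemma \ref{lem:ell}, $|q|\le C\|A\|_{L^2(\DD_8)}$ in every tangent frame of $S$. Letting the frame go to infinity gives $q=0$. So $S$ is a Willmore surface. It is of class $W^{3,4}_{loc}\subset C^{2,1/2}_{loc}$, and Schauder estimates for $H$ and $\eta$ in turn show that it is smooth.

Passing to the limit in \eqref{eq:mono} gives
\[
\rho^{-2}|S'\cap B_\rho|\le2\pi-\frac\delta4+\frac1{2\rho}\int_{S'\cap B_\rho}|H|.
\]
The last term tends to zero as $\rho\to\infty$, because $H\in L^2(S')$ and the area grows quadratically. By the theorem of Kuwert and Sch\"atzle, $S$ inverts to a closed embedded Willmore surface. Every compact subdomain of $S$ embeds in the sphere $\Gamma_n$ for large $n$, so this closed surface has genus zero. By Bryant's theorem it is round. Hence $S$ is a plane, which contradicts $|A(0)|\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glob}]
By Jensen's inequality and $|\Gamma_t|\ge mJ_*$,
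\[
\int e(J)\,d\mu_{op}\ge m\,e(|\Gamma_t|/m)\ge m\min_{J\ge J_*}e(J).
\]
So \eqref{eq:thr} and \eqref{eq:diss} give $W(\Gamma_t)\le8\pi-\delta$ on $[0,T)$ for some $\delta>0$. Proposition \ref{pro:static} yields
\[
\int_0^T\fr^{-3}dt\le C\big(T+E(X_0)\big).
\]
By Theorem \ref{thm:crit}, $T=\infty$.

For the uniform bounds, note that Proposition \ref{pro:static} gives a fixed $\ell\in(0,1]$ that satisfies the first condition of Proposition \ref{pro:shape} whenever $D(t_0)\le1$. Put $\delta'=\eps\ell^3/3$, and choose $t'$ with $\int_{t'}^\infty D\,dt\le\delta'$. Every interval of length $\delta'$ in $[t',\infty)$ contains a time at which $D\le1$. From each such time the shape is controlled for a time $3\delta'$, with uniform constants. So the shape is controlled on $[t'+\delta',\infty)$, and Proposition \ref{pro:cont} applies.
\end{proof}

\section{Convergence to Equilibrium Configurations}
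We use the \L ojasiewicz--Simon method, which was applied to inextensible vesicles in \cite{Le}. The form we need is \cite[Theorem 2]{FM}. Let $\mathcal X\subset\widetilde{\mathcal X}\subset\mathcal X^*$ be continuous embeddings of Banach spaces, induced by an inner product. Suppose that a $C^2$ function $\mathcal F$ has a real analytic gradient with values in $\widetilde{\mathcal X}$. Suppose also that at a critical point $x_\infty$ the derivative of the gradient is Fredholm of index zero. Then, for some $\theta\in[1/2,1)$ and all $x$ near $x_\infty$,
\[
|\mathcal F(x)-\mathcal F(x_\infty)|^\theta\le C\|\nabla\mathcal F(x)\|_{\widetilde{\mathcal X}}.
\]

\begin{proof}[Proof of Theorem \ref{thm:conv}]
\emph{Step 1: a limit along a sequence.} The bounds of Proposition \ref{pro:cont} make $D$ Lipschitz in time. Since $D$ is integrable, $D\to0$. There are $t_n\to\infty$ and $x_n\in\R^3$ such that $\Gamma_{t_n}-x_n$ converges smoothly to an embedded surface $\Sigma$, together with the tension. By Lemma \ref{lem:dual}, the limit tension is a constant $\sigma_\infty$, and $\cW+\sigma_\infty H$ is a constant $q_\infty$ on $\Sigma$. Put $E_\infty=\lim E(t)$.

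\emph{Step 2: removing the stretching variable.} Let $\hat J=|\Gamma|/m$ and $\hat\sigma=e'(\hat J)$, and put
\[
\hat E(\Gamma)=W(\Gamma)+m\,e(\hat J).
\]
The number $\hat J$ is the mean of $J$ with respect to $\mu_{op}$, and $J$ stays in a compact subset of $(0,\infty)$. So \eqref{eq:osc} gives $\|J-\hat J\|_{L^2}\le CD^{1/2}$. Taylor's formula, and Lemma \ref{lem:dual} in overlapping frames, then give a number $q(t)$ with
\begin{equation}\label{eq:red}
0\le E-\hat E\le CD,\qquad \|\cW+\hat\sigma H-q(t)\|_{H^{-1/2}(\Gamma_t)}\le CD^{1/2}.
\end{equation}

\emph{Step 3: the gradient inequality.} Near $(0,q_\infty)$ in $H^{7/2}(\Sigma)\times\R$ consider
\[
\mathcal F(h,q)=\hat E(\Gamma_h)-q\big(|\Omega_h|-|\Omega_0|\big),
\]
where $\Omega_h$ is enclosed by $\Gamma_h$ and $|\Omega_0|$ is the conserved volume. The first component of its gradient is $\cW+\hat\sigma H-q$, multiplied by a positive analytic function of $(h,\nabla h)$. The second component is $|\Omega_0|-|\Omega_h|$.

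Since $H^{3/2}(\Sigma)$ is an algebra and $e$ is analytic, the gradient is analytic with values in $H^{-1/2}(\Sigma)\times\R$. It vanishes at $(0,q_\infty)$. Its derivative there is a compact perturbation of $\mathrm{diag}(\frac12\Delta_\Sigma^2+1,\,1)$, so it is Fredholm of index zero.

Suppose that $t$ is large and that $\Gamma_t-x_n=\Gamma_h$ with $h$ small in $H^{7/2}$. Then $q(t)$ is close to $q_\infty$ by \eqref{eq:red}. The gradient inequality and \eqref{eq:red} give
\begin{equation}\label{eq:LS}
(E-E_\infty)^\theta\le CD^{1/2}+CD^\theta\le CD^{1/2}.
\end{equation}

\emph{Step 4: convergence.} We may assume $E>E_\infty$ for all $t$, since otherwise the solution is eventually stationary. Fix $0<\kappa<1-\theta$, and put $s=1-(1-\kappa)/(2\theta)\in(0,1/2)$. While \eqref{eq:LS} holds,
\[
-\frac d{dt}(E-E_\infty)^\kappa\ge cD^s.
\]
We have $\|u\|_{L^2(\Gamma_t)}\le CD^{1/2}$, and all tangential derivatives of $u$ are bounded. Interpolation gives $\|u\|_{C^j(\Gamma_t)}\le C_jD^s$ for every $j$. Hence, as long as $h$ stays small,
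\[
\int_{t_n}^t\|u\|_{C^j(\Gamma_{t'})}dt'\le C_j\big(E(t_n)-E_\infty\big)^\kappa.
\]
For large $n$ the right side is small. Then $h$ stays small in $C^0$, and by the uniform derivative bounds also in $H^{7/2}$. By continuity, the estimate holds for all $t\ge t_n$.

The reach is bounded below, so $u|_{\Gamma_t}$ extends to a vector field on $\R^3$ whose $C^j$ norms are integrable in time. The flow of this field converges smoothly to a diffeomorphism. Therefore $X(\cdot,t)$ converges smoothly to an embedding. By Step 1, the limit has constant stretching and constant $\cW+e'(J_\infty)H$.
\end{proof}

\section{Remarks on Some General Cases}
\subsection{Admissible laws and data}
An energy $\int_\Gamma\psi(\varrho)\,d\mu$ of a conserved density $\varrho=1/J$ corresponds to $e(J)=J\psi(1/J)$. For example, $\psi(\varrho)=\frac k2(\varrho-\varrho_0)^2$ with $k,\varrho_0>0$ satisfies \eqref{eq:hyp}. Analyticity of $e$ is used only in Section 6.

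Take the law \eqref{eq:law} with $\lambda=0$, and $\Gamma_{op}=\Gamma_0$ with $X_0$ the inclusion. Then \eqref{eq:thr} reduces to $W(\Gamma_0)<8\pi$, for every $\mathfrak c_3$. Such spheres exist for every isoperimetric ratio \cite{Sc}. Composing $X_0$ with a diffeomorphism supported in a small disc makes $\max J$ and $1/\min J$ as large as we like, at an arbitrarily small cost in energy.

The limit need not be round. Indeed, it cannot be round if $E(X_0)<4\pi+m\,e(J_*)$. In the example above, this holds whenever $\Gamma_0$ is not round and $\mathfrak c_3$ is large.

\subsection{Cases not covered}
We do not claim that the constant $8\pi$ is sharp. Above it, or in higher genus, Theorem \ref{thm:crit} leaves open whether the reach can vanish in finite time. Shear elasticity, unequal viscosities and spontaneous curvature are not treated here.

\appendix
\section{Estimates Involving $\cA_1$ and $\cA_2$}
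Let $\mathbb Y_1\subset\mathbb Y_0$ be reflexive Banach spaces. A bounded operator $\cA:\mathbb Y_1\to\mathbb Y_0$ has \emph{maximal regularity} if $\partial_t+\cA$ is an isomorphism from
\[
\{\phi\in L^q(0,1;\mathbb Y_1)\cap W^{1,q}(0,1;\mathbb Y_0):\ \phi(0)=0\}\quad\text{onto}\quad L^q(0,1;\mathbb Y_0).
\]
We use the following standard facts \cite[Chapters 3 and 4]{PS}. The property does not depend on $q\in(1,\infty)$ or on the length of the interval. Solutions are continuous with values in $(\mathbb Y_0,\mathbb Y_1)_{1-1/q,q}$, and initial data in that space are allowed.

A compact operator $\mathcal K:\mathbb Y_1\to\mathbb Y_0$ satisfies $\|\mathcal K\phi\|_{\mathbb Y_0}\le\eps\|\phi\|_{\mathbb Y_1}+C_\eps\|\phi\|_{\mathbb Y_0}$ for every $\eps>0$. So it is a small perturbation on short time intervals, and it preserves maximal regularity.

By the Fourier multiplier theorem, the model operators
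\[
\tfrac18\Lambda^3:W^{4,p}\to W^{1,p},\qquad b_0\cdot\nabla+\tfrac14a_0\Lambda:W^{1,p}\to L^p
\]
on $\R^2$ have maximal regularity for $1<p<\infty$. The constants are uniform for bounded $b_0$ and for $a_0$ in a compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:MR}
Let $h\in W^{2,6}(\Sigma)$ with $\|h\|_\infty<\fr(\Sigma)$, and let $a>0$ and $b$ be continuous. Then
\[
\cA_1(h):W^{4,6}\to W^{1,6},\qquad \cA_2(h,a,b):W^{1,6}\to L^6
\]
depend continuously on $(h,a,b)\in W^{2,6}\times C^0\times C^0$ and have maximal regularity.
\end{lemma}

\begin{proof}
Continuity follows from Lemma \ref{lem:CDM}, since $W^{1,6}$ is an algebra contained in $C^0$.

For smooth $\chi$, the commutator $[\cS,\chi]$ is compact from $L^6$ to $W^{1,6}$, because the kernel of its gradient is $O(|x-y|^{-1})$. Hence $[\cA_i,\chi]$ is compact. The part of $\nabla\cA_1\phi$ in which the derivative falls on $\gamma\nu$ is also compact, because $\cS:L^6\to C^0$ is compact.

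Given $\delta>0$, cover $\Sigma$ by small charts with overlap bounded independently of $\delta$. Choose them so that $g_{ij}$ is Euclidean at each center, and so that $\nabla X_h$, $a$ and $b$ oscillate by at most $\delta$ in each chart. On a plane,
\[
\ve_3\cdot\cS(\varphi\ve_3)=\tfrac14\Lambda^{-1}\varphi,\qquad \dv\cS(\nabla\tau)=-\tfrac14\Lambda\tau.
\]
By Lemma \ref{lem:CDM}, on functions supported in a chart, $\cA_i$ therefore equals the corresponding model operator, up to an operator of norm $C\delta$ and a compact operator.

Let $\{\chi_j\}$ be a subordinate partition of unity, and let $\psi_j$ be cutoffs equal to one on the support of $\chi_j$. Take $q=6$. Apply the model estimates to $\chi_j\phi$, and sum the sixth powers. For small $\delta$ and then a short time interval, all errors are absorbed. This gives the a priori estimate.

For existence, let $\phi_j$ solve the model problem with right side $\chi_jF$, and put $\phi=\sum\psi_j\phi_j$. The same estimates show that $(\partial_t+\cA_i)\phi-F$ has at most half the norm of $F$. A Neumann series completes the proof.
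\end{proof}

\section{The Monotonicity Inequality}
The following inequality is due to Simon \cite{Sim}. For a closed surface $\Gamma$ and any ball $B_\rho$,
\begin{equation}\label{eq:mono}
\rho^{-2}|\Gamma\cap B_\rho|\le\frac14W(\Gamma)+\frac1{2\rho}\int_{\Gamma\cap B_\rho}|H|\,d\mu.
\end{equation}
To prove it, center the ball at the origin and insert $v=x/\max(|x|,\rho)^2$ in $\int\dv_\Gamma v=\int Hv\cdot\nu$. With $s=x\cdot\nu/|x|^2$, this gives
\[
2\rho^{-2}|\Gamma\cap B_\rho|=\rho^{-2}\int_{\Gamma\cap B_\rho}H\,x\cdot\nu+\int_{\Gamma\setminus B_\rho}(Hs-2s^2).
\]
Now use $Hs-2s^2\le H^2/8$. Applying the Cauchy--Schwarz inequality to the last term of \eqref{eq:mono} gives $|\Gamma\cap B_\rho|\le CW(\Gamma)\rho^2$.

\end{document}
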